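# The Polterovich–Shelukhin conjecture for Kähler surfaces of positive geometric genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polterovich and Shelukhin conjectured that every closed symplectic manifold has Hamiltonian diffeomorphisms arbitrarily far, in Hofer's metric, from all autonomous ones. We prove this for every compact Kähler surface with $b_2^+>1$, for every Kähler form and all nearby symplectic forms. We also embed the free product $\mathbb R*\mathbb R$ in every asymptotic cone of the Hamiltonian group. The same conclusions hold in any dimension for manifolds containing two Lagrangian tori with nonzero intersection number. Nothing is assumed about the fundamental group or about holomorphic spheres.

## 1. Introduction

### 1.1. Background and main result

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. The Hofer norm $\|\phi\|_H$ of $\phi\in\mathrm{Ham}(M,\omega)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over Hamiltonians with time-one map $\phi$. It defines a bi-invariant metric $d_H$. Write $\mathrm{Aut}$ for the set of time-one maps of autonomous Hamiltonian flows and $\mathrm{Ham}^k$ for the set of $k$-th powers, so that $\mathrm{Aut}\subset\mathrm{Ham}^k$. The asymptotic cone associated with a non-principal ultrafilter $\mathcal U$ is the group of sequences $(\phi_N)$ with $\|\phi_N\|_H=O(N)$, modulo those with $\lim_{\mathcal U}\|\phi_N\|_H/N=0$.

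Polterovich and Shelukhin [PS1] conjectured that $d_H(\cdot,\mathrm{Aut})$ is always unbounded; the question is Problem 22 in [MS]. They proved this for surfaces of genus at least four. Chor [Ch] treated genus two and three, Khanevsky [Kh] the torus, and Polterovich and Shelukhin [PS2] recently the sphere.

In higher dimensions, [PS1, PSS, Zh] treat products with a surface. Wang [Wa] treats symplectically aspherical manifolds with two Lagrangian tori that meet once, generate a free product in $\pi_1$, and satisfy an atoroidality condition. These results use a large fundamental group to isolate a few periodic orbits. Free subgroups of asymptotic cones were found in [AG, Ch, Wa, PS2].

Our main result proves the conjecture for Kähler surfaces under a single hypothesis on the intersection form.

**Theorem 1.1.** *Let $(M,\omega)$ be a compact Kähler surface with a nonzero holomorphic $2$-form, or equivalently with $b_2^+>1$. Then*
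$$\sup_{\phi\in\mathrm{Ham}(M,\omega)}d_H(\phi,\mathrm{Aut})=\infty,$$
*and every asymptotic cone of $\mathrm{Ham}(M,\omega)$ contains $\mathbb R*\mathbb R$, hence the free group $\mathbb F_2$. The same holds for every symplectic form sufficiently $C^1$-close to $\omega$.*

This covers all K3 surfaces, all Kähler elliptic surfaces with $p_g>0$, and all surfaces of general type with $p_g>0$, including rigid ones. For a generic cohomology class of symplectic forms, no Lagrangian surface has a nonzero rational homology class. We therefore need a configuration that survives perturbation of $\omega$.

**Definition 1.2.** The manifold $(M,\omega)$ satisfies *condition (A)* if it contains closed connected hypersurfaces $S_0,S_1$ such that:

- the characteristic foliation of $S_j$ is the orbit foliation of an Anosov flow, whose weak stable and weak unstable bundles $E_j^-$ and $E_j^+$ are oriented;
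- $S_0\cap S_1\ne\varnothing$, and for each of the four choices of signs, $E_0^\pm$ and $E_1^\pm$ are transverse along $S_0\cap S_1$, with an intersection sign independent of the point.

It satisfies *condition (B)* if it contains two Lagrangian tori with nonzero homological intersection number.

Theorem 1.1 combines the next two results.

**Theorem 1.3.** *Every compact Kähler surface with a nonzero holomorphic $2$-form satisfies (A).*

**Theorem 1.4.** *If $(M,\omega)$ satisfies (A) or (B), it has autonomous Hamiltonian flows $f_0^t,f_1^t$ with the following property. Given nonzero real numbers $t_1,\dots,t_{2m}$, put*
$$\Phi_N=f_0^{Nt_{2m}}f_1^{Nt_{2m-1}}\cdots f_0^{Nt_2}f_1^{Nt_1}.$$
*There is $c>0$ such that for every large $N$, and some $k$ depending on $N$,*
$$d_H(\Phi_N,\mathrm{Aut})\ge d_H(\Phi_N,\mathrm{Ham}^k)\ge cN.$$

Condition (B) retains only the homological part of Wang's hypothesis. It holds, for example, on Calabi–Yau manifolds with a large complex structure limit:

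**Proposition 1.5.** *Let $M$ be a fibre of a smooth projective family of $n$-folds over a smooth connected quasi-projective curve. Give it a Kähler form in the class of a relatively ample line bundle. If the monodromy around some puncture has a Jordan block of size $n+1$ on $H_n(M;\mathbb C)$, then $M$ satisfies (B).*

**Remark 1.6.** We do not prove the full conjecture; in particular, nothing here applies to $\mathbb{CP}^2$. Nor do we bound the distance to $\mathrm{Ham}^k$ for a fixed $k$, as [Wa] does under its stronger hypotheses.

### 1.2. Organization and outline of the proof

The proof of Theorem 1.1 has three steps.

- **Almost Lagrangian surfaces.** The real part of a holomorphic $2$-form is symplectic off the canonical divisor. Its almost holomorphic curves are almost Lagrangian for $\omega$, as in hyperkähler rotation [HL]. We construct such curves by Donaldson's method [Do], and keep them away from the divisor with the sections of Auroux, Gayet and Mohsen [AGM]. Thin tubes around them have Anosov boundaries, for the same reason that weak magnetic flows in negative curvature are Anosov.
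- **Linked twist maps.** We compose twists along these hypersurfaces, following the eggbeaters of [PS1, Wa]. All periodic orbits that stay near the hypersurfaces have the same fixed point index.
- **Continuation in small steps.** We raise the Hamiltonian away from the hypersurfaces. This multiplies the generators of opposite parity by a high power of the Novikov variable, and forces the loop rotation operator of [PS1] to be nontrivial on a large action scale. The weighting of generators is borrowed from relative symplectic cohomology [Va].

Section 2 proves Theorem 1.3 and Proposition 1.5. Section 3 recalls Floer theory. Section 4 derives Theorems 1.4 and 1.1 from a criterion on periodic orbits, which is proved in Section 5.

## 2. Constructions of closed examples

Cohomologous Kähler forms are symplectomorphic by Moser's argument. A Kähler form can also be *flattened* near a point, in any holomorphic coordinates, without changing its class. Indeed, take a local potential $u\ge c|z|^2$ with $u(0)=0$, and replace it by its regularized maximum with $c|z|^2/2+c'$, where $c'>0$ is small.

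### 2.1. A normal form near the canonical divisor

Let $M$ be as in Theorem 1.3.

**Lemma 2.1.** *There are an iterated blow-up $\hat M\to M$ and a simple normal crossing divisor $Z\subset\hat M$ with the following property. For every small $\varepsilon>0$, the manifold $X=\hat M\setminus Z$ has an almost Kähler structure $(g,J,\eta)$ and a symplectic form $\omega'$ such that:*

1. *Every compact subset of $(X,\omega')$ has a neighbourhood that embeds symplectically in $(M,\omega)$.*
2. *The form $\omega'$ is self-dual for $g$, and $|\langle\omega',\eta\rangle|\le\varepsilon|\omega'|$.*
3. *The form $\eta$ extends smoothly to $\hat M$ and restricts to zero on each component of $Z$.*
4. *The divisor $Z$ is covered by small coordinate bidiscs $U_\alpha$, $\alpha\geq1$, in which it is $\{z=0\}$ or $\{zw=0\}$. On $U_\alpha$, the data $(g,J,\eta,\omega')$ are pulled back from smooth nondegenerate data on a bidisc $V_\alpha$, by $\varphi_\alpha(z,w)=(z^m,w)$ or $(z^m,w^{m'})$ respectively. The discs forming $\varphi_\alpha(Z\cap U_\alpha)$ are $\eta$-Lagrangian. In the second case they are orthogonal planes in a Euclidean metric near the origin. The number of charts and the exponents do not depend on $\varepsilon$.*

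*Proof.* **Step 1.** Blow up until the holomorphic form $\Omega$ has divisor $\sum(m_i-1)Z_i$, where $m_i\ge2$ and $Z=\bigcup Z_i$ has simple normal crossings. The exceptional curves $E_l$ lie in $Z$. At each crossing there are coordinates with $\Omega=d(z^m)\wedge d(w^{m'})$, since a unit factor can be absorbed by integrating in $z$ and taking an $m$-th root.

Choose a Kähler form $\omega_0$ in a class $[\omega]-\sum a_l[E_l]$ with $a_l>0$, and flatten it in these coordinates. Off the exceptional curves, $\omega_0=\omega+dd^c\psi$, where $\psi\to-\infty$ along them. Replace $\psi$ by its regularized maximum with a very negative constant. This gives a Kähler form on $M$ in the class $[\omega]$, equal to $\omega_0$ near any given compact subset of $X$. So (1) holds for $\omega_0$.

**Step 2.** Identify a neighbourhood of $Z_i$ with a disc bundle in its holomorphic normal bundle. Use a diffeomorphism whose derivative along $Z_i$ is the orthogonal splitting, and which is given by the coordinates near the crossings. Let $\pi$ be the projection, $u=\|z\|^2$ the squared fibre norm, and $\theta$ the angular form of the Chern connection.

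Let $\Omega^{(i)}$ be the leading term of $\Omega$ on the normal bundle, locally $f(w)\,d(z^{m_i})\wedge dw$. Put $\omega^{(i)}=\pi^*(\omega_0|_{Z_i})+\frac12d(u\theta)$. Then $\Omega-\Omega^{(i)}=O(\|z\|^{m_i})$ and $\omega_0-\omega^{(i)}=O(\|z\|)$, and both differences vanish near the crossings. Radial integration gives primitives of sizes $O(\|z\|^{m_i+1})$ and $O(\|z\|^2)$.

Cut these primitives off between radii $r_0$ and $2r_0$, and subtract their differentials. We obtain closed forms $\Omega_1,\omega_1$ that equal the models for $\|z\|\le r_0$ and satisfy
$$|\Omega_1-\Omega|=O(r_0)|\Omega|,\qquad |\omega_1-\omega_0|=O(r_0).$$
The Moser isotopy from $\omega_0$ to $\omega_1$ fixes $Z$, so (1) holds for $\omega_1$.

**Step 3.** Choose $\vartheta_i$ with $\vartheta_i'(u)>0$ for $u>0$, equal to $u^{m_i}$ near $0$ and to $u$ for $u\ge r_0^2/2$. Put
$$\omega'=\omega_1+\tfrac12\sum_i d\big((\vartheta_i(u)-u)\theta\big).$$
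For small $r_0$, this is Kähler off $Z$ in the model regions. Near a crossing it is a product of two rotationally symmetric area forms.

Given a compact subset of $X$, change $\vartheta_i$ very near $0$ to be linear with positive slope. The resulting symplectic form on $\hat M$ agrees with $\omega'$ near that subset. The linear path from it to $\omega_1$ is symplectic, and its Moser field is radial in the fibres, so it preserves $Z$. This proves (1).

**Step 4.** On $X$, the forms $\eta=\operatorname{Re}\Omega_1$, $\operatorname{Im}\Omega_1$ and $\omega'$ have positive squares. Their mutual wedge products vanish outside the cut-off regions of Step 2, and have relative size $O(r_0)$ there. They therefore span the self-dual forms of a conformal class. Choose $g$ in this class with $|\eta|=\sqrt2$, and define $J$ by $\eta=g(J\cdot,\cdot)$. Then (2) holds for small $r_0$, and (3) is clear.

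In the coordinate $\zeta=z^{m_i}$ we have $\Omega_1=f(w)\,d\zeta\wedge dw$, and near $\zeta=0$ the function $\vartheta_i(u)$ is a squared Hermitian norm of $\zeta$. At a crossing the same holds in both variables. This gives (4), using fixed bidiscs at the crossings and thin bidiscs over a fixed cover of the rest of $Z$. ∎

### 2.2. Two transverse curves

We first construct line bundles with trivial holonomy along $Z$. Take a regular neighbourhood of $Z$ containing the closures of all the $U_\alpha$. By (3), $\eta=d\lambda$ there, and we may arrange that $\lambda$ has zero periods on loops in $Z$. Let $\chi$ be a cut-off equal to $1$ on the $U_\alpha$.

For each integer $k>0$, choose a closed form $\gamma_k$ such that
$$\tfrac1{2\pi}\big(k(\eta-d(\chi\lambda))+\gamma_k\big)$$
is integral in $H^2_c(X)$. We can take $\gamma_k$ to be a bounded combination of finitely many fixed forms supported away from the $U_\alpha$. The corresponding Hermitian line bundle has a connection that is trivial near $Z$. Adding $-ik\chi\lambda$ to it gives a bundle $\mathcal L_k\to\hat M$ with curvature $-i(k\eta+\gamma_k)$ and a parallel unit section $\mathbf e$ along $Z$. Since $U_\alpha$ is simply connected, $\mathcal L_k|_{U_\alpha}$ is pulled back, with its connection, from $V_\alpha$.

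From now on, lengths are measured in $g_k=kg$. Estimates hold for $k$ large in terms of $\varepsilon$, and **their constants depend on neither $k$ nor $\varepsilon$**. The symbol $o(1)$ refers to $k\to\infty$ with $\varepsilon$ fixed. Bounds on sections include ten derivatives.

At a point of $X$, the pair of $1$-jets $(s_0,\partial s_0,s_1,\partial s_1)$ of two sections lies in a Hermitian space $\mathbb C^6$. Put
$$\mathcal B=\{s_0=0,\ \partial s_0=0\}\cup\{s_1=0,\ \partial s_1=0\}\cup\{s_0=s_1=0,\ \partial s_0\wedge\partial s_1=0\}.$$
This set has complex codimension three. In a bounded region, its $\delta$-neighbourhood has volume $O(\delta^6)$.

**Lemma 2.2.** *There are constants $\delta,\rho>0$ and bounded sections $s_0,s_1$ of $\mathcal L_k$ such that $\bar\partial s_j=o(1)$, $|s_j|\ge1$ within distance $2\rho$ of $Z$, and the pair of jets is everywhere at distance at least $\delta$ from $\mathcal B$.*

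*Proof.* **Step 1: reference sections.** Add the chart $\varphi_0=\mathrm{id}$ on $U_0=V_0=X$. Choose compact sets $V'_\alpha\subset V_\alpha$ whose preimages cover $\hat M$. In each $V'_\alpha$ choose a maximal $1$-separated set of *centres*.

For a centre $p$, use the sections $\sigma_{p,0},\sigma_{p,1},\sigma_{p,2}$ of [Do]. In rescaled Darboux coordinates and radial gauge, they are
$$e^{-|z|^2/4},\qquad z_1e^{-|z|^2/4},\qquad z_2e^{-|z|^2/4},$$
cut off at radius $k^{1/6}$. At distance $d$ from $p$, they are $O(e^{-d^2/5})$, and their $\bar\partial$-derivatives are $o(1)e^{-d^2/5}$. For $d\le1$, their $1$-jets form a uniformly nondegenerate basis of $\mathbb C^3$. Pull these sections back to $\hat M$.

For each Lagrangian disc $P$ in $\varphi_\alpha(Z\cap U_\alpha)$, extend $\mathbf e$ by parallel transport along normal geodesics. As in [AGM], consider the section
$$\chi_P\,e^{-\operatorname{dist}(\cdot,P)^2/2}\,\mathbf e.$$
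Here $0\le\chi_P\le1$ is a cut-off, independent of $k$, equal to $1$ on $P\cap V'_\alpha$. Without the cut-off, this section is holomorphic in the flat model. So it is bounded and has $\bar\partial=o(1)$.

On $P$ it is a nonnegative multiple of $\mathbf e$. By (4), the same is true on the other disc near a crossing, and elsewhere on that disc it is $o(1)$. The sum $s_Z$ of all these pulled-back sections therefore satisfies $\operatorname{Re}(s_Z/\mathbf e)\ge1/2$ on $Z$.

**Step 2: random sections.** Put
$$s_j=C_0s_Z+\sum_{p,l}a_{j,p,l}\,\sigma_{p,l},$$
where the coefficients are independent and uniformly distributed in the unit disc. These sections are bounded and have $\bar\partial s_j=o(1)$. The bounds are independent of $\varepsilon$, because the rescaled charts become flat and their number is fixed.

Choose $C_0$ so that $|s_j|\ge2$ on $Z$ for all coefficients. The gradient bound then gives $\rho$. At distance at least $2\rho$ from $Z$, balls of radius $\rho$ map isometrically to the charts, so they are Euclidean up to $o(1)$. Let $C_1$ be a Lipschitz constant, valid for all coefficients, for the distance of the jets from $\mathcal B$.

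**Step 3: transversality.** We use the Lovász local lemma [AS]. It says that finitely many events can all be avoided if each has probability at most $P_0$, each is mutually independent of all but at most $D_0$ others, and $eP_0(D_0+1)\le1$.

Take $\delta\ll\rho$, and a maximal $\delta$-separated subset of $\{\operatorname{dist}(\cdot,Z)\ge2\rho\}$. Put $D=\delta^{-1/8}$. At a point $x$ of this net, discard from $s_j$ the terms whose centre $p\in V'_\alpha$ is not within $D$ of $\varphi_\alpha(x)$. For small $\delta$, Gaussian decay shows that this changes the jets by at most $\delta$.

Call $x$ *bad* if the truncated jets are within $(C_1+2)\delta$ of $\mathcal B$. Some centre lies within distance $1$ of the image of $x$ in its chart. Conditioning on all coefficients except the six at that centre shows that $x$ is bad with probability $O(\delta^6)$.

Each event involves $O(D^4)$ coefficients. Since the charts have bounded degree, each coefficient occurs in $O(D^4\delta^{-4})$ events. Thus $D_0=O(\delta^{-5})$, and the local lemma applies for a fixed small $\delta$. If no net point is bad, the Lipschitz bound gives the required estimate at distance at least $2\rho$ from $Z$. Nearer to $Z$, it follows from $|s_j|\ge1$. ∎

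### 2.3. Proof of Theorem 1.3

Let $\varpi=\omega'/|\omega'|_{g_k}$. It defines the same characteristic foliations as $\omega'$. By (4), the tensors $\nabla\varpi$, $\nabla J$, $\gamma_k$ and the curvature of $g_k$ are $o(1)$ on $X$, with their derivatives. Choose $k$ so large that all $o(1)$ terms are at most $\varepsilon$, and put
$$r=\sqrt\varepsilon,\qquad \Sigma_j=\{s_j=0\},\qquad S_j=\{|s_j|=r\}.$$
We show that, for small $\varepsilon$, suitable components of $S_0$ and $S_1$ satisfy (A) for $\omega'$. The theorem then follows from (1). In the first two steps we omit the index $j$.

**Step 1: a negatively curved metric.** By Lemma 2.2, $|\partial s|\ge\delta/2$ wherever $|s|\le\delta/2$. So $\Sigma$ is a closed surface in $X$ with uniformly bounded geometry and a tubular neighbourhood of uniform width. Every point with $|s|\le r$ lies within $O(r)$ of it.

The tangent and normal planes of $\Sigma$ are $J$-complex up to $O(\varepsilon)$. A self-dual form orthogonal to $\eta$ is the real part of a $(2,0)$-form for $J$. So by (2), $\varpi$ restricts to $O(\varepsilon)$ on both planes.

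Identify the normal bundle with $T^*\Sigma$ by $v\mapsto\varpi(v,\cdot)$. The norm $\|v\|=|\nabla_vs|$ then defines a metric $g_\Sigma$ on $\Sigma$, uniformly equivalent to the induced metric. We claim that its curvature lies between two negative constants when $\varepsilon$ is small.

Let $\varepsilon\to0$ and choose arbitrary base points on $\Sigma$. On balls of fixed radius, a subsequence of the data converges with several derivatives. The limit consists of a ball in flat $\mathbb C^2$ with Kähler form $\eta_0$, a bundle $\mathcal L$ of curvature $-i\eta_0$, a holomorphic section $s$ transverse to zero, and $\varpi=\operatorname{Re}\Theta$ for a constant nonzero $(2,0)$-form $\Theta$.

In this limit, $\iota_v\Theta\mapsto\nabla_vs$ is a holomorphic isomorphism from the canonical bundle of $\Sigma$ to $\mathcal L|_\Sigma$. By the definition of $g_\Sigma$, it is an isometry up to a constant factor. Hence the Gauss curvature form of $g_\Sigma$ is $-\eta_0|_\Sigma$, which proves the claim.

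**Step 2: the Anosov property.** Define $\Psi(q,v)=\exp_q(rv)$ on $\{\|v\|\le2\}\subset T^*\Sigma$. We claim that, in $C^3$,
$$r^{-2}\Psi^*|s|^2=\|v\|^2+O(r),\qquad r^{-1}\Psi^*\varpi=\omega_{\mathrm{can}}+O(r).\tag{2.1}$$
The first formula is Taylor's theorem. For the second, write in cotangent coordinates
$$\exp^*\varpi-\omega_{\mathrm{can}}=A\,dq_1\wedge dq_2+\sum B_{il}\,dq_i\wedge dv_l+C\,dv_1\wedge dv_2.$$
This form is bounded. Its values along the zero section and its exterior derivative are $O(\varepsilon)$, with their derivatives. Therefore $\partial_vA=O(\varepsilon)$ at $v=0$, so that $A=O(\varepsilon+|v|^2)$ and $B_{il}=O(\varepsilon+|v|)$. Substituting $rv$ for $v$ and dividing by $r$ gives (2.1).

Thus $S$ is identified with the unit cotangent bundle of $g_\Sigma$. Its characteristic foliation is spanned by a vector field that is $O(r)$-close in $C^1$ to the geodesic field. By Step 1, these geodesic flows are Anosov with uniform constants. Their weak stable and unstable planes make an angle with the cotangent fibres that is bounded below.

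The cone criterion [FH] now shows that, for small $\varepsilon$, the characteristic flow is Anosov and satisfies a similar angle bound. Since $\Psi$ contracts the fibres by $r$, the planes $E^\pm\subset TX$ are $O(r)$-close to the complex line $\ker\partial s$. Orient them by this line.

**Step 3: the intersections.** Along $S_0\cap S_1$, both sections have norm $r\ll\delta$. By Lemma 2.2, the lines $\ker\partial s_0$ and $\ker\partial s_1$ are uniformly transverse there. Complex lines meet positively, so all four pairs $E_0^\pm,E_1^\pm$ meet transversely and positively.

Finally, $c_1(\mathcal L_k)^2>0$ for large $k$, so $s_0$ and $s_1$ have a common zero. Near it, in a unitary trivialization, $(s_0,s_1)$ maps onto a ball of uniform radius. Hence some point has $|s_0|=|s_1|=r$. The components of $S_0$ and $S_1$ through this point satisfy (A). ∎

### 2.4. Proof of Proposition 1.5

After a finite base change, semistable reduction [KKMS] extends the family projectively over the puncture, with smooth total space and reduced normal crossing fibre. Choose a Kähler form on the total space whose class on the smooth fibres is a multiple of the given one.

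Where $n+1$ components meet, the family has the form $z_0\cdots z_n=t$. Flatten the Kähler form at these points. For small $t\neq0$, each of them gives a Lagrangian torus $\{|z_0|=\dots=|z_n|\}$ in the fibre $M_t$. Let $\mathcal N$ be the logarithm of the local monodromy. By Clemens's Picard–Lefschetz theorem [Cl], the image of $\mathcal N^n$ in $H_n(M_t;\mathbb Q)$ lies in the span of these tori.

By Deligne's theorem [De, 4.2.6], the global monodromy representation is semisimple. The algebra that it spans is therefore semisimple, and it contains $\mathcal N^n\ne0$. So $\mathcal N^ng\mathcal N^n\ne0$ for some monodromy operator $g$.

Since $\mathcal N$ is skew for the intersection form, there are classes $a,b$ with $\mathcal N^na\cdot g\mathcal N^nb\ne0$. Thus $L\cdot gL'\ne0$ for two of the tori, possibly equal. Symplectic parallel transport realizes $g$ by a symplectomorphism. Together with Moser's argument, it also identifies $M_t$ with $M$ up to scale. ∎

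## 3. Preliminaries

### 3.1. Some Floer theory

Let $\Lambda_0$ be the ring of series $\sum a_iT^{e_i}$ with $a_i\in\mathbb Q$ and $0\le e_i\to\infty$. Let $\Lambda_+$ be its maximal ideal. This is a valuation ring, so matrices have Smith normal forms. Also, a finitely generated submodule of a module with $\ell$ generators has at most $\ell$ generators.

We use loops $x:\mathbb R/2\mathbb Z\to M$ in **all** free homotopy classes. A nondegenerate orbit of a $2$-periodic Hamiltonian $H$ has index
$$\operatorname{ind}(x)=\operatorname{sign}\det\big(1-D\phi_H^2(x(0))\big).$$
If all orbits are nondegenerate, the Floer complex $CF(H)$ is the free $\Lambda_0$-module on their orientation lines, graded modulo $2$ by the index. We use the conventions of [Va] and the following standard properties.

- **(F1) Weights.** A nondecreasing homotopy $H_s$ gives a continuation chain map over $\Lambda_0$. Each term $T^e$ in it comes from a solution $u$, possibly broken and with sphere bubbles, for which
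$$e=E(u)+\iint(\partial_sH_s)(t,u)\,dt\,ds.$$
Here $E(u)\ge0$ is the energy. If $H_s$ is independent of $s$ near the graph of an orbit $x$, the constant solution contributes $x\mapsto x$.
- **(F2) Functoriality.** Up to chain homotopy over $\Lambda_0$, these maps depend only on their ends and are compatible with composition. For a function $a(t)\ge0$, we have $CF(H+a)=CF(H)$, and the continuation map is homotopic to multiplication by $T^{\int_0^2a}$.
- **(F3) Naturality.** Time shifts and loops of Hamiltonian diffeomorphisms act on Floer data. They identify the corresponding complexes and continuation maps.

In dimension four these properties follow from classical transversality [HS, Se], and Theorem 1.1 needs nothing more. For arbitrary $M$ they rest on virtual techniques; see [Pa, Va], and [Us, BX] for noncontractible orbits.

### 3.2. The loop rotation operator

Suppose that $H$ is $1$-periodic. Shifting time by $1$ and continuing back to the original auxiliary data gives a chain map $R$ of $CF(H)$. Modulo $\Lambda_+$, it is the signed permutation $R_0$ induced by $x(t)\mapsto x(t+1)$, and $R_0^2=1$. The next lemma is a form of the divisibility argument of [PS1].

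**Lemma 3.1.** *Let $H$ be $1$-periodic with nondegenerate $2$-periodic orbits. Let $k$ be a power of $2$ larger than the rank of $CF(H)$. If $d_H(\phi_H^1,\mathrm{Ham}^k)<b$, then $T^{8b}(1-R)^2$ is null-homotopic over $\Lambda_0$.*

*Proof.* A nearby $k$-th power is generated both by a $1/k$-periodic Hamiltonian $G$ and by a $1$-periodic Hamiltonian $F$ with $\int_0^1\operatorname{osc}(F_t-H_t)\,dt<b$. The loop $\phi_F^t(\phi_G^t)^{-1}$ is $1$-periodic, so its action commutes with the time shift by $1$. By (F3), we may assume that $F=G$. Choose $1$-periodic functions $a_\pm(t)$ with
$$H+a_-<G<H+a_+,\qquad B_0:=\int_0^2(a_+-a_-)\,dt<2b.$$

Let $V$ be the direct limit of $HF(G')$ over nondegenerate $2$-periodic Hamiltonians $G'<G$. The shift by $1/k$ acts on $V$ by an operator $P$ with $P^{2k}=1$. Continuation from $H+a_-$ and to $H+a_+$ gives maps
$$HF(H)\xrightarrow{\ i\ }V\xrightarrow{\ j\ }HF(H).$$
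By (F2), both $ji$ and $ij$ equal $T^{B_0}$. Also $iR=P^ki$. In particular, $T^{B_0}V$ lies in the image of $i$, which has fewer than $k$ generators.

The submodule $(1-P^k)T^{B_0}V$ is killed by $1+P^k$. It is therefore a module over $\mathbb K\otimes\Lambda_0$, where $\mathbb K=\mathbb Q[z]/(z^k+1)$ is a field of degree $k$. A nonzero cyclic module over this ring reduces to $\mathbb K$ modulo $\Lambda_+$, so it needs $k$ generators over $\Lambda_0$. Hence the submodule is zero. It follows that $A=T^{2B_0}(1-R)$ vanishes on homology.

The cycles form a free direct summand of $CF(H)$, and $A$ maps them to boundaries. So $A$ is homotopic to a chain map $A'$ that vanishes on cycles. Then $dA'=A'd=0$, so $A'$ takes values in the cycles. Thus $(A')^2=0$, and $A^2$ is null-homotopic. ∎

## 4. Linked twist maps

Let $H$ and $K\ge0$ be $1$-periodic Hamiltonians, and put $H^\tau=H+\tau K$. The *speed* of a loop $x$ is $\int_0^2K(t,x(t))\,dt$. It is the rate at which the action of $x$ changes with $\tau$. Call a $2$-periodic orbit *slow* if its speed is less than $1$.

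**Proposition 4.1.** *Let $\Delta>0$, and suppose that the slow orbits of $H^\tau$ are nondegenerate for all $|\tau|\le\Delta$. Let $\mathcal O$ be a nonempty finite set of orbits of $H$ of period $2$ but not $1$. Assume that $\mathcal O$ is invariant under the shift by $1$, and that $K$ vanishes near the graphs of its orbits. Suppose that one of the following holds for $|\tau|\le\Delta$.*

*(a) All slow orbits of all the $H^\tau$ have the same index.*

*(b) For some integer $q\ge1$, each $H^\tau$ has at most $q$ slow orbits outside $\mathcal O$, and $\big|\sum_{x\in\mathcal O}\operatorname{ind}(x)\big|>12q$.*

*Then $d_H(\phi_H^1,\mathrm{Ham}^k)\ge\Delta/200$ for some $k$.*

The proof is in Section 5. We apply the proposition in the following setting.

For $j=0,1$, let $\mu_j$ be a defining function on a collar of $S_j$ in case (A), or the action coordinates near the torus $L_j$ in case (B). Subscripts of $\mu$ are read modulo $2$. Let $f_j^t$ be the flow of $h\circ\mu_j$, for a compactly supported function $h$ chosen below.

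For radii $a<a'$, let $0\le\kappa\le1$ vanish on $\{|\cdot|\le a\}$ and equal $1$ on $\{|\cdot|\ge a'\}$. Extend $\kappa\circ\mu_j$ by $1$. Choose bump functions $b_1,\dots,b_{2m}\ge0$ of integral $1$, supported in consecutive disjoint intervals of $(0,1)$, and put
$$H=\sum_i b_i(t)\,Nt_i\,h\circ\mu_i,\qquad K=\sum_i b_i(t)\,\kappa\circ\mu_i.$$
Then $\phi_H^1=\Phi_N$. Let $g_i$ be the time-one map of $(Nt_ih+\tau\kappa)\circ\mu_i$, with $t_{i+2m}=t_i$. A $2$-periodic orbit of $H^\tau$ is a sequence $x_{i+1}=g_i(x_i)$ indexed by $\mathbb Z/4m$, and its speed is $\sum_i\kappa(\mu_i(x_i))$. A slow orbit therefore satisfies
$$|\mu_i(x_i)|=|\mu_i(x_{i+1})|<a'\quad\text{for all }i.\tag{4.1}$$
If all these numbers are less than $a$, then $K$ vanishes near the graph of the orbit.

### 4.1. Fixed point indices

The orbits are the intersection points of $\mathcal G=\prod_i\operatorname{graph}(g_i)$ with
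$$\mathcal D=\{(u_i,v_i)_i: v_{i-1}=u_i\}\subset(M\times M)^{4m}.$$
An orbit is nondegenerate exactly when the intersection is transverse. Its index is then the intersection sign, up to a universal sign.

Suppose that the oriented graph of $Dg_i$ is close to a product $P_i\times Q_i$ of oriented $n$-planes, where $Q_{i-1}$ and $P_i$ are uniformly transverse. The map $(u_i,v_i)_i\mapsto(u_i-v_{i-1})_i$ on $\prod(P_i\times Q_i)$ is a direct sum of isomorphisms $Q_{i-1}\oplus P_i\to T_{x_i}M$. So the orbit is nondegenerate, and
$$\operatorname{ind}(x)=\pm\prod_i\operatorname{sign}(Q_{i-1},P_i),\tag{4.2}$$
where the first sign depends only on $m$ and $n$.

### 4.2. Proof of Theorem 1.4 under condition (A)

**Step 1: choices.** Write $\mu$ for either defining function, $\psi^s$ for its flow and $\xi$ for its vector field. A volume-preserving Anosov flow on a closed connected manifold is mixing unless it is a suspension with constant roof [FH]. Multiply $\mu$ by a positive function so that two closed orbits on $\{\mu=0\}$ have incommensurable periods. Then $\psi^s$ is mixing on that level.

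The nearby levels are Anosov, with strong bundles $E^s,E^u$ that are continuous on a closed collar. The symplectic orthogonal of $E^s\oplus E^u$ is an invariant plane field containing $\xi$. Choose a continuous section $Y$ of it with $d\mu(Y)=1$. Then
$$D\psi^s(Y)=Y+\ell(x,s)\xi.$$
Since $\ell$ is a continuous additive cocycle, $|\ell(x,s)|\le C(1+|s|)$. Take one constant $C>0$ for both hypersurfaces.

Choose $h$ with $h(e)=e+4Ce^2$ near $0$, and put $a'=2a$. Take $a$ so small that this formula holds, with $h'\in[3/4,3/2]$, for $|e|\le a'$. Require also that the transversality and the signs in (A) persist on $\{|\mu_0|,|\mu_1|\le a'\}$.

**Step 2: indices.** The map $g_i$ is $x\mapsto\psi^{s_i(\mu(x))}(x)$, where $s_i=Nt_ih'+\tau\kappa'$. Choose $c_0>0$ so that, for $|\tau|\le c_0N$ and $|e|\le a'$,
$$\frac{s_i(e)}{Nt_i}\in\Big[\frac12,2\Big],\qquad\frac{s_i'(e)}{Nt_i}\ge4C.$$
On the tangent space of a level, $Dg_i=D\psi^{s_i}$. In the remaining direction,
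$$Dg_i(Y)=Y+(\ell+s_i')\xi,\qquad\frac{\ell+s_i'}{Nt_i}\ge C$$
for large $N$.

As $N\to\infty$, the graph of $Dg_i$ therefore approaches $E^-_x\times E^+_{g_i(x)}$ if $t_i>0$, and $E^+_x\times E^-_{g_i(x)}$ if $t_i<0$. The convergence is uniform in $x$ and $\tau$. The flow preserves the orientations of $E^s$ and $E^u$, the shear has the sign of $t_i$, and the collar is connected. So the limiting orientation differs from the product orientation by a sign depending only on $i$.

By (4.1), (4.2) and condition (A), all slow orbits are nondegenerate and have the same index.

**Step 3: an orbit of period two.** Condition (A) makes $S_0$ and $S_1$ transverse, so their intersection contains distinct points $y,y'$. Put $y_1=y'$, and $y_i=y$ for the other $i\in\mathbb Z/4m$. Take $\tau=0$.

By mixing, as $N\to\infty$ there are points $z_i\to y_i$ with $g_i(z_i)\to y_{i+1}$. Thus $\mathcal G$ contains a point $\mathbf z$ tending to $\mathbf y=(y_i,y_{i+1})_i\in\mathcal D$.

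On a small fixed coordinate ball around $\mathbf y$, write $\mathcal D$ as the zero set of the linear map $\Pi=(u_i-v_{i-1})_i$. By Step 2, $\Pi|_{\mathcal G}$ is a local diffeomorphism on this ball, with uniformly bounded inverse derivative. Since $\mathcal G$ is closed, the segment from $\Pi(\mathbf z)$ to $0$ lifts to it for large $N$. The endpoint of the lift is an orbit with $x_i\to y_i$.

This orbit has $x_1\ne x_{1+2m}$, and $K$ vanishes near its graph. Let $\mathcal O$ consist of it and its shift. Proposition 4.1(a) applies with $\Delta=c_0N$. ∎

### 4.3. Proof of Theorem 1.4 under condition (B)

Make $L_0$ and $L_1$ transverse by a Hamiltonian isotopy. Choose $a$ so small that, for $|\rho|,|\rho'|\le2a$, the tori $\mu_0^{-1}(\rho)$ and $\mu_1^{-1}(\rho')$ meet transversely, with one point near each point of $L_0\cap L_1$ and no others. Take $h(\rho)=|\rho|^2/2$ on this ball. Put $a'=a+\varrho$, where $0<\varrho<a/2$ is chosen below. Given $\varrho$ and $\kappa$, we restrict to $|\tau|\le c_0N$ with $c_0$ small.

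In action-angle coordinates, $Dg_i$ is a shear by the large definite matrix $Nt_iI+\tau\operatorname{Hess}\kappa$. Its graph approaches the product of the tangent spaces to the torus, with an orientation depending only on $i$. An orbit satisfying (4.1) has an itinerary $(y_i)\in(L_0\cap L_1)^{4m}$. By (4.2), it is nondegenerate, and its index is the product of the intersection signs of the $y_i$, up to one overall sign.

Fix an itinerary and put $D=4mn$. The points $x_i$ are smooth functions of $\rho=(\mu_i(x_i))_i\in\mathbb R^D$. Let $\theta_i(\rho)$ be the difference of the angle coordinates of $x_{i+1}$ and $x_i$, lifted to $\mathbb R^n$. It does not depend on $N$ or $\tau$. The orbits with this itinerary are the solutions of
$$\Big(t_i\rho_i+\frac\tau N\nabla\kappa(\rho_i)-\frac1N\theta_i(\rho)\Big)_i\in\frac1N\mathbb Z^D.$$

The left side is $C^1$-close to the linear isomorphism $(t_i\rho_i)_i$, so it is an embedding. Counting lattice points gives $(va^D+o(1))N^D$ solutions with all $|\rho_i|<a$, where $v>0$ depends only on $n$ and the $t_i$. For small $c_0$, there are at most $(v(a+2\varrho)^D+o(1))N^D$ solutions satisfying (4.1). The same count shows that only $O(N^{D/2})$ of these have period $1$.

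Let $\mathcal O$ consist of the orbits with all $|\rho_i|<a$ that do not have period $1$. Summing over itineraries,
$$\Big|\sum_{x\in\mathcal O}\operatorname{ind}(x)\Big|=\big(|L_0\cdot L_1|^{4m}va^D+o(1)\big)N^D.$$
The number of other slow orbits is at most
$$\big(|L_0\cap L_1|^{4m}v\,((a+2\varrho)^D-a^D)+o(1)\big)N^D.$$
For small $\varrho$, Proposition 4.1(b) applies with $\Delta=c_0N$. ∎

### 4.4. Proof of Theorem 1.1

Condition (A) holds by Theorem 1.3. It is $C^1$-open in $\omega$, because Anosov vector fields form a $C^1$-open set and their invariant bundles vary continuously. Theorem 1.4 now gives the assertion about $\mathrm{Aut}$.

Send $t$ in the $j$-th factor of $\mathbb R*\mathbb R$ to the sequence $(f_j^{Nt})_N$. This defines a homomorphism to the asymptotic cone. An element not conjugate into a factor is conjugate to a word as in Theorem 1.4. Its image is nontrivial, since $\|\Phi_N\|_H\ge d_H(\Phi_N,\mathrm{Aut})\ge cN$.

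If a nontrivial element of a factor lay in the kernel, so would its commutator with a nontrivial element of the other factor. We have just excluded this, so the homomorphism is injective. The same argument applies under condition (B). ∎

## 5. Proof of Proposition 4.1

### 5.1. Continuation in small steps

Nondegeneracy of all $2$-periodic orbits is generic among $1$-periodic Hamiltonians [Ro]. By Baire's theorem, an arbitrarily small perturbation of $H$ makes $H^\tau$ nondegenerate for every $\tau\in\Delta\mathbb Q\cap[-\Delta,\Delta]$.

The pairs $(\tau,x)$, where $x$ is an orbit of $H^\tau$ of speed at most $3/4$, form a compact set of nondegenerate orbits. By the implicit function theorem, the hypotheses survive the perturbation for orbits of speed at most $1/2$, with $\mathcal O$ replaced by the nearby orbits. For the same reason, we may arrange beforehand that $K>0$ outside a small neighbourhood of the graphs of $\mathcal O$. This leaves room for transversality perturbations that keep homotopies monotone.

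Fix $k$ as in Lemma 3.1 for the perturbed $H$. It suffices to prove that $d_H(\phi_H^1,\mathrm{Ham}^k)\ge\Delta/128$. Suppose not. Then there are $B<\Delta/16$ and an odd map $\Gamma$ over $\Lambda_0$ with
$$T^B(1-R)^2=d\Gamma+\Gamma d\quad\text{on }CF(H).\tag{5.1}$$

For a large integer $L$, put $\epsilon=\Delta/L$ and $C_j=CF(H^{j\epsilon})$ for $|j|\le L$. Let $R_j$ be the rotation operator of $C_j$. Let $c_j:C_j\to C_{j+1}$ be the continuation map of $H^{j\epsilon}+\epsilon\chi(s)K$, where $\chi$ is a fixed function increasing from $0$ to $1$.

Choose all almost complex structures to converge to a fixed one as $L\to\infty$. Any further perturbations needed for transversality are taken monotone, away from the graphs of $\mathcal O$, and of size $o(\epsilon)$.

**Lemma 5.1.** *For large $L$, the following congruences hold modulo $T^{\epsilon/4}$, for all $j$.*

1. *If the generator $x$ has speed greater than $1/2$, then $c_jx\equiv0$.*
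2. *If $x\in\mathcal O$, then $c_jx\equiv x$, and $R_jx$ is congruent to the shift of $x$.*

*Proof.* Let $L\to\infty$, and consider solutions $u$ contributing terms $T^e$ with $e<\epsilon/4$ to maps $c_j$. Pass to a subsequence with $j\epsilon\to\tau$.

The energies tend to zero, so there are eventually no sphere bubbles. By Floer compactness, any sequence of translates of components of these solutions subconverges to a solution of zero energy, that is, to an orbit of $H^\tau$. Hence the loops $u(s,\cdot)$ approach the set of orbits of $H^\tau$, uniformly in $s$.

By (F1), some loop of each solution has speed at most $1/4+o(1)$. A subsequence of these loops converges to an orbit $z$ of speed at most $1/4$. This orbit is nondegenerate, hence isolated. The loops of a broken solution, together with its asymptotic orbits, form a connected set. So all of them converge to $z$. In particular, the initial orbit eventually has speed less than $1/2$. This proves (1).

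Suppose that the initial orbit lies in $\mathcal O$. Along a subsequence, it equals $z$. Then $u$ lies in a thin tube around the graph of $z$, in which $K=0$ and there is no other orbit. So $u$ runs from $z$ to $z$ and is homotopic to the constant cylinder. Its energy is therefore zero, and it is constant. The same argument applies to the continuation map in $R_j$. This proves (2). ∎

### 5.2. The case of equal indices

Call the parity of $\mathcal O$ even. Put
$$\alpha=c_{-1}\cdots c_{-L}:C_{-L}\to C_0,\qquad\beta=c_{L-1}\cdots c_0:C_0\to C_L.$$
Under hypothesis (a), every odd generator has speed greater than $1/2$. By Lemma 5.1, $\alpha$ and $\beta$ are divisible by $T^{\Delta/4}$ on odd elements. For $x\in\mathcal O$, equation (5.1) gives
$$T^B\beta(1-R)^2\alpha x=d\beta(\Gamma\alpha x)+\beta\Gamma\alpha(dx).$$

Both $\Gamma\alpha x$ and $dx$ are odd, so the right side is divisible by $T^{\Delta/4}$. Modulo $\Lambda_+$, however, $\beta(1-R)^2\alpha x$ equals $2x-2x'$, where $x'$ is the shift of $x$. This is nonzero because $x$ does not have period $1$. Hence $B\ge\Delta/4$, a contradiction.

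### 5.3. The case of a large index sum

For a map $A$ of finite free $\Lambda_0$-modules, let $\operatorname{rk}_eA$ be the number of its elementary divisors $T^s$ with $s\le e$. The Smith normal form gives two other descriptions. It is the least rank of a map congruent to $A$ modulo $T^{e'}$ for some $e'>e$. It is also the largest dimension of a subspace, over the fraction field, on which $A$ raises valuations by at most $e$.

By the first description, $\operatorname{rk}_e$ is subadditive and does not increase under composition. By the second, maps $A:F_1\to F_2$ and $A':F_2\to F_3$ satisfy
$$\operatorname{rk}_eA+\operatorname{rk}_eA'\le\operatorname{rank}F_2+\operatorname{rk}_{2e}(A'A).\tag{5.2}$$
To see this, intersect such a subspace for $A$ with the preimage of one for $A'$.

**Step 1: ranks of the continuation maps.** Let $W$ be the $(-1)$-eigenspace of the shift on the span of $\mathcal O$. Regard it as a submodule of each $C_j$, and let $w$ be its rank. Hypothesis (b) gives
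$$|\operatorname{rank}W^{\mathrm{ev}}-\operatorname{rank}W^{\mathrm{odd}}|>6q.\tag{5.3}$$

Define $\alpha$ and $\beta$ as before, with $c_j$ replaced by the chain map $\frac12(1-R_{j+1})c_j$. By Lemma 5.1, this map is congruent modulo $T^{\epsilon/4}$ to a map of rank at most $w+q$ that is the identity on $W$. Its minors of size $w+2q$ are therefore divisible by $T^{q\epsilon/4}$.

By the Cauchy–Binet formula, the minors of this size of $\alpha$ and $\beta$ are divisible by $T^{q\Delta/4}$. The first $w$ elementary divisors of these maps are units. So the $(w+2q)$-th, if it exists, has exponent at least $\Delta/8>2B$. Thus
$$\operatorname{rk}_{2B}\alpha\le w+2q,\qquad\operatorname{rk}_{2B}\beta\le w+2q.$$

**Step 2: an approximate summand.** Modulo $\Lambda_+$, the map $\beta\alpha$ is the identity on $W$. So $\beta\alpha W$ has a graded complement $Y_+$ in $C_L$. Put $Y=\beta^{-1}Y_+$ and $Y_-=\alpha^{-1}Y$. We obtain splittings
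$$C_{-L}=W\oplus Y_-,\qquad C_0=\alpha W\oplus Y,\qquad C_L=\beta\alpha W\oplus Y_+.$$
In these splittings, $\alpha$ and $\beta$ are block diagonal. Their first blocks are invertible, so their second blocks have $\operatorname{rk}_{2B}\le2q$. The chain map equations give
$$d_{21}\alpha_{11}=\alpha_{22}d_{21},\qquad\beta_{11}d_{12}=d_{12}\beta_{22}.$$
Hence the blocks $d_{21}$ and $d_{12}$ of the differential of $C_0$ have $\operatorname{rk}_{2B}\le2q$. The same bound holds for $d_{11}^2=-d_{12}d_{21}$.

**Step 3: the Euler characteristic.** The first diagonal block of (5.1) is
$$T^B\big((1-R)^2\big)_{11}=d_{11}\Gamma_{11}+\Gamma_{11}d_{11}+d_{12}\Gamma_{21}+\Gamma_{12}d_{21}.$$
The block $((1-R)^2)_{11}$ equals $4$ modulo $\Lambda_+$, so it is invertible. Restrict the equation to even elements, take $\operatorname{rk}_B$, and apply (5.2):
$$\operatorname{rank}W^{\mathrm{ev}}\le\operatorname{rk}_B(d_{11}|_{\mathrm{ev}})+\operatorname{rk}_B(d_{11}|_{\mathrm{odd}})+4q\le\operatorname{rank}W^{\mathrm{odd}}+6q.$$
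The same inequality holds with the parities exchanged. This contradicts (5.3) and proves Proposition 4.1. ∎
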